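\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\DG}{\mathcal{D}(\mathcal{G})}
\newcommand{\ccinfty}{C_c^\infty}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}

\title{Burghelea's conjecture for groups and ample groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Burghelea's conjecture on periodic cyclic homology for all groups whose centralisers are of type $FP$, and for their actions on totally disconnected spaces. We also show that the analogous statement fails for an amenable ample groupoid of homological dimension two. As a by-product, the centre of the fundamental group of any closed aspherical manifold is finitely generated.
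\end{abstract}

\maketitle

\section{Introduction}

Periodic cyclic homology is the recipient of the Chern character, and for convolution algebras it tends to be much more accessible than $K$-theory. With Matui's HK-conjecture \cite{MATUI} in mind, Pagliuca and Voigt \cite{PV} have developed the equivariant theory for ample groupoids as a tool for studying the $K$-theory of their $C^*$-algebras. Any such approach has to deal with the decomposition of cyclic homology over the space of loops in the groupoid. For the Steinberg algebra $\DG$ of an ample groupoid $\G$, the units contribute the homology of $\G$. If $\G$ has torsion-free isotropy and finite homological dimension and satisfies the Baum-Connes conjecture, then by a theorem of Proietti and Yamashita \cite{PY} this summand already accounts for all of $K_*(C^*_r(\G)) \otimes \CC$. Whether periodic cyclic homology computes $K$-theory is therefore the question whether the loops of infinite order contribute nothing.

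For a group $G$ this question goes back to 1985. Let $g \in G$ be an element of infinite order with centraliser $C_g$. Burghelea \cite{BURGHELEA} identified the contribution of $g$ to the cyclic homology of $\CC G$ with the homology of $C_g/\langle g \rangle$, and he conjectured that its contribution to periodic cyclic homology vanishes if $G$ has a finite classifying space. The difficulty is to show that passing to the quotient by a central infinite cyclic subgroup cannot destroy finite dimensionality. This has been established for particular classes of groups, among them linear groups in characteristic zero, groups of cohomological dimension two and hyperbolic groups, see \cite{ECKMANN}, \cite{JI}, \cite{EM}. The arguments use the algebraic or geometric structure of the groups at hand. Without a bound on the dimension there are counterexamples, even of type $F_\infty$ \cite{EM}.

We prove two results, which point in opposite directions. The first needs nothing but a finiteness condition. If $C$ is any group of type $FP$ over $\QQ$ and $z \in C$ is central of infinite order, then $C/\langle z \rangle$ is again of type $FP$ over $\QQ$, see Theorem \ref{centralquotient}. Hence Burghelea's conjecture holds for every group whose centralisers are of type $FP$, and so does its analogue for all ample transformation groupoids of such a group, see Theorem \ref{burghelea}. It also follows that every group of type $FP$ has finitely generated centre, see Theorem \ref{centre}. For fundamental groups of closed aspherical manifolds this answers an old question from the theory of torus actions, compare \cite{LR}.

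The second result, Theorem \ref{counterexample}, shows that finite dimensionality alone is not enough in the world of groupoids. There is an amenable ample groupoid $\G$ with torsion-free isotropy and homological dimension two over $\ZZ$, such that the loops of infinite order contribute nontrivially to $HP_0(\DG)$. It is a central extension by $\ZZ$ of a principal groupoid with nonzero homology in all positive even degrees. So periodic cyclic homology can see more than $K$-theory even when the Baum-Connes conjecture holds and the dimension is very small.

The first result rests on the fact that cycles of high degree in the bar complex are rationally trivial if their steps lie in a fixed finite set. The Bass trace conjecture, which is closely related to Burghelea's conjecture, has recently been proved for all groups \cite{OPENAI}. As we recall it, that work also exploits the vanishing of chains with short steps, and we claim no priority for this principle. Our proof of it is self-contained apart from the Lov\'asz local lemma. It combines exponentially distributed shifts of distance functions, as in \cite{MPX}, with randomised rounding, and it was suggested by Gromov's smoothing technique \cite{GROMOV}. The periodic resolutions to which we apply it are those of Eisenbud \cite{EISENBUD}. The counterexample is modelled on the iterated resolutions used by Dranishnikov \cite{DRANISHNIKOV} in dimension theory, and the mechanism which keeps its homology alive is a variant of Goodwillie's nilpotence theorem \cite{GOODWILLIE}. The device of smoothing and then rounding a chain is borrowed from quantitative topology, compare \cite{CDMW}.

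We stress that Burghelea's original conjecture is not settled here. Centralisers in a group with finite classifying space need not be of type $FP$, and our counterexample is a groupoid and not a group.

The paper has the following structure. Section \ref{section:preliminaries} contains the facts about homology, cyclic homology and the local lemma that we need. In section \ref{section:chains} we prove the vanishing result for chains with bounded steps and apply it to periodic resolutions. The consequences for groups of type $FP$ are drawn in section \ref{section:fp}. Section \ref{section:counterexample}, which does not depend on the two preceding sections, gives the counterexample.

All groups are countable, and all ample groupoids and totally disconnected locally compact spaces are second countable and Hausdorff. Our notation for groupoids follows \cite{PV}. In particular, $\ccinfty(X)$ consists of the compactly supported locally constant complex functions on $X$, and $\G_{ad}$ is the space of loops in $\G$.

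\section{Preliminaries} \label{section:preliminaries}

In this section we set up our conventions and state the known results on which we rely.

\subsection{Homology}

Let $\G$ be an ample groupoid and let $k$ be a commutative ring. We write $k\G$ for the Steinberg algebra over $k$, so that $\DG = \CC\G$. Essential $k\G$-modules are the same as $\G$-equivariant sheaves of $k$-modules on $\G^{(0)}$, see \cite{STEINBERG}. We describe such modules by their stalks, on which exactness can be tested. The constant sheaf is denoted by $k$.

The standard resolution $P_*$ of $k$ has as stalk at $x$ in degree $q$ the free $k$-module on $(\G^x)^{q + 1}$, and its boundary is the alternating sum of the maps which omit one entry. The modules $P_q$ are flat. The homology of $\G$ with coefficients in a right module $M$ is $H_*(\G; M) = \Tor_*^{k\G}(M, k)$, compare \cite{CM}. We say that $\G$ has homological dimension at most $d$ over $k$ if $H_q(\G; M) = 0$ for all $M$ and all $q > d$.

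A group $G$ is of type $FP_\infty$ over $k$ if $k$ has a resolution by finitely generated projective $kG$-modules, and of type $FP$ over $k$ if in addition the cohomological dimension $\cd_k G$ is finite. If no ring is mentioned then $k = \ZZ$.

\subsection{Localisation in cyclic homology}

The Hochschild, cyclic and periodic cyclic homology of $\DG$ are those of the cyclic module $\ccinfty(Z_*)$, where $Z_q$ is the space of composable tuples $(\gamma_0, \dots, \gamma_q)$ with $\gamma_0 \cdots \gamma_q \in \G_{ad}$, see \cite{ACM}. Every open and closed conjugation invariant set $U \subseteq \G_{ad}$ determines a direct summand, given by the condition $\gamma_0 \cdots \gamma_q \in U$. We indicate it by the subscript $U$. For the units one writes $[1]$, and
\begin{equation} \label{units}
HP_i(\DG)_{[1]} \cong \prod_{j} H_{i + 2j}(\G; \CC).
\end{equation}
The next lemma is due to Burghelea for groups, and versions for groupoids can be found in \cite{CRAINIC}, \cite{ACM}.

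\begin{lemma} \label{hyperbolic}
Let $\G$ be a central extension of an ample groupoid $\N$ by $\ZZ$, and let $z \subseteq \G_{ad}$ be the section given by the generator of $\ZZ$. Then
$$
HH_*(\DG)_z \cong H_*(\G; \CC), \qquad HC_*(\DG)_z \cong H_*(\N; \CC).
$$
\end{lemma}

\begin{proof}
On the standard resolution over $\CC$ define
$$
t(\gamma_0, \dots, \gamma_q) = (-1)^q (z^{-1} \gamma_q, \gamma_0, \dots, \gamma_{q - 1}).
$$
The $\G$-coinvariants of $P_*$, with the operator induced by $t$, form the summand of $\ccinfty(Z_*)$ at $z$. This gives the first isomorphism.

Let $b$ be the boundary of $P_*$, and let $b'$ be the acyclic boundary obtained by leaving out the last face. Then $b(1 - t) = (1 - t) b'$, and $1 - t$ is injective because $t^{q + 1} = z^{-1}$ on $P_q$. Thus $P_*/(1 - t)$ is a resolution of $\CC$ by $\N$-modules. Its terms are direct summands of the flat $\N$-modules $P_q/(z - 1)$. Its coinvariants form Connes' complex, and the second isomorphism follows.
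\end{proof}

\subsection{The local lemma}

We use the following invariant form of the theorem of Moser and Tardos \cite{MT}. A detailed treatment for infinitely many variables is given in \cite{BERNSHTEYN}.

\begin{lemma} \label{lll}
Let $Q$ be a group, let $I$ be a compact interval, and let $\nu$ be the product measure on $I^Q$ associated with a probability measure on $I$. Let $B \subseteq I^Q$ be a Borel set which depends only on the coordinates in a finite set $F$ with $|F| \geq 2$. If $3 \, \nu(B) \, |FF^{-1}| \leq 1$ then there is a $Q$-invariant probability measure on $I^Q$ for which $B$ is a null set.
\end{lemma}

\begin{proof}
Start with a sample of $\nu$ and proceed in rounds. In each round give the translates $gB$ independent uniform labels. Resample the coordinates in $gF$ whenever $gB$ occurs and has a smaller label than all other translates with which it shares a coordinate. The witness tree estimate of Moser and Tardos shows that the expected number of resamplings of each translate is finite. Hence almost surely every coordinate is eventually constant. Almost surely no translate of $B$ occurs in the limit, since it would otherwise be resampled infinitely often. The law of the limit is the required measure.
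\end{proof}

\section{Chains with bounded steps} \label{section:chains}

In this section $Q$ is a group with a finite symmetric generating set $S$ containing $1$, and we assume that $\Delta = |S| \geq 2$. We write $d$ for the left invariant word metric. A ball of radius $r$ has at most $\Delta^r$ elements. By a \emph{path of length $n$} we mean a tuple $(x_0, \dots, x_n)$ in $Q$ with $d(x_{i - 1}, x_i) \leq 1$ for all $i$.

\subsection{Random weights}

For a finitely supported probability measure $\mu$ on $Q$ put
$$
f_\mu(v) = \sum_{x \in Q} \mu(x) d(x, v).
$$
Given a bounded function $\xi: Q \rightarrow \RR$, let $W_\xi(\mu)$ be the set of points at which $\xi - f_\mu$ attains its maximum. This set is finite and nonempty.

\begin{prop} \label{weights}
For all sufficiently large $n$ there is a $Q$-invariant probability measure on $[0, n]^Q$ such that almost every $\xi$ has the following property. If $\mu$ is supported on a path of length $n$, then $|W_\xi(\mu)| \leq n$.
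\end{prop}

\begin{proof}
Put $\eta = n^{-1/2}$, and let $F$ be the ball of radius $3n$ around $1$. We first show that a failure of the property forces one of a limited number of coincidences.

Suppose that $\xi \in [0, n]^Q$ and $|W_\xi(\mu)| > n$, where $\mu = \sum_i \mu_i \delta_{x_i}$ for a path $(x_0, \dots, x_n)$ with $x_0 = 1$. The maximum $\tau$ of $\xi - f_\mu$ lies in $[-n, n]$. So every $v \in W_\xi(\mu)$ satisfies $f_\mu(v) \leq 2n$ and belongs to $F$. With $s_i = \mu_i + \cdots + \mu_n$ we have
$$
f_\mu(v) = d(x_0, v) + \sum_{i = 1}^n s_i \, (d(x_i, v) - d(x_{i - 1}, v)),
$$
and the differences in this formula have absolute value at most $1$. Choose independent random variables $s_i'$ with mean $s_i$ and values in $\{\lfloor n s_i \rfloor/n, (\lfloor n s_i \rfloor + 1)/n\}$, and let $f'$ be defined by the same formula with $s_i'$ in place of $s_i$. For every $v$ we have $|f'(v) - f_\mu(v)| \leq 1$, and $f'(v)$ has mean $f_\mu(v)$ and variance at most $1/(4n)$. By Chebyshev's inequality $|f'(v) - f_\mu(v)| \leq \eta$ holds with probability at least $3/4$. We can therefore fix the $s_i'$ so that this inequality holds for at least $k = \lceil n/2 \rceil$ elements of $W_\xi(\mu)$. Choose $\tau' \in \eta \ZZ \cap [-n, n]$ with $|\tau - \tau'| \leq \eta$ and put $\theta = \tau' + f'$. Then
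\begin{equation} \label{coincidence}
\begin{aligned}
\xi(v) &\leq \theta(v) + 2 && \text{for all } v \in F, \\
|\xi(v) - \theta(v)| &\leq 2 \eta && \text{for at least } k \text{ elements } v \in F.
\end{aligned}
\end{equation}

There are at most $\Delta^n$ paths starting at $1$. The sequence $(\lfloor n s_i \rfloor)_i$ is monotone with values in $\{0, \dots, n\}$, which leaves at most $4^n$ possibilities for it and $8^n$ for $(s_i')_i$. Hence $\theta$ belongs to a set $\Theta$ of at most $3n^2 (8 \Delta)^n$ functions which does not depend on $\xi$. Let $B$ be the set of all $\xi$ satisfying \eqref{coincidence} for some $\theta \in \Theta$.

Now put $t = 3 \log \Delta$ and $q = \exp(-tn) = \Delta^{-3n}$. Let $\nu$ be the product measure for which the coordinates have density $t \exp(-ts)/(1 - q)$ on $[0, n]$. Fix $\theta$ and write
$$
a_v = \nu(|\xi(v) - \theta(v)| \leq 2 \eta), \qquad b_v = \nu(\xi(v) > \theta(v) + 2).
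$$
Let $p_v$ be the minimum of $1$ and $\exp(-t(\theta(v) + 2))$. Then $b_v + q \geq p_v$, and within distance $2$ of $\theta(v)$ the density is at most $2t \exp(4t) p_v$. It follows that $a_v \leq c \eta (b_v + q)$ with $c = 8t \exp(4t)$. The probability of \eqref{coincidence} is thus at most
$$
\sum_{J \subseteq F, \, |J| = k} \; \prod_{v \in J} a_v \prod_{v \in F \setminus J} (1 - b_v) \leq (c \eta)^k \prod_{v \in F} ((b_v + q) + (1 - b_v)) \leq 3 (c \eta)^k,
$$
since $q |F| \leq 1$. For $n \geq c^2$ we obtain
$$
3 \, \nu(B) \, |FF^{-1}| \leq 27 \, n^2 (8 \Delta^7)^n (c \, n^{-1/2})^{n/2},
$$
and the right hand side tends to zero. For large $n$ Lemma \ref{lll} therefore provides an invariant probability measure for which all translates of $B$ are null sets.
\end{proof}

\subsection{Collapsing paths}

Let $P_*$ be the standard resolution of $Q$ over $\RR$, and let $O_*$ be the real oriented chain complex of the full simplex with vertex set $Q$. The stabilisers of simplices are finite, so $O_*$ is also a projective resolution of $\RR$ over $\RR Q$.

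\begin{prop} \label{collapse}
For all sufficiently large $n$ there is a $Q$-equivariant augmentation preserving chain map $\Psi: P_* \rightarrow O_*$ which sends every path of length $n$ to zero.
\end{prop}

\begin{proof}
Let $\xi \in [0, n]^Q$ and let $\sigma$ be a tuple in $Q$. Denote by $|\sigma|$ the simplex of probability measures supported on the entries of $\sigma$. The nonempty subsets of the sets $W_\xi(\mu)$ with $\mu \in |\sigma|$ form a simplicial complex $N_\xi(\sigma)$, whose vertices lie in a finite set depending only on $\sigma$ and $n$. This complex is the nerve of the cover of $|\sigma|$ by the sets $\{\mu \mid v \in W_\xi(\mu)\}$. These sets are closed and convex, because $f_\mu(v)$ is affine in $\mu$. By the nerve theorem $N_\xi(\sigma)$ is contractible. It contains $N_\xi(\tau)$ for every face $\tau$ of $\sigma$, and we have $N_{g\xi}(g \sigma) = g N_\xi(\sigma)$ for $g \in Q$.

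For every finite contractible complex $N$ with vertices in $Q$ and every reduced cycle in $N$, choose once and for all a chain in $N$ with this boundary. By induction on the degree we define augmentation preserving chain maps $\Psi_\xi: P_* \rightarrow O_*$, simultaneously for all $\xi$, such that $\Psi_\xi(\sigma)$ is a chain in $N_\xi(\sigma)$. If the first entry of $\sigma$ is $1$, let $\Psi_\xi(\sigma)$ be the chosen chain in $N_\xi(\sigma)$ with boundary $\Psi_\xi(\partial \sigma)$. Extend this to all tuples by $\Psi_{g\xi}(g \sigma) = g \Psi_\xi(\sigma)$.

For fixed $\sigma$ the map $\xi \mapsto \Psi_\xi(\sigma)$ is Borel and takes finitely many values. Its integral with respect to the measure from Proposition \ref{weights} defines an equivariant chain map $\Psi$. If $\sigma$ is a path of length $n$ then almost surely $N_\xi(\sigma)$ has dimension less than $n$, and so $\Psi(\sigma) = 0$.
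\end{proof}

\begin{thm} \label{periodic}
Let $Q$ be a group such that $\QQ$ has an eventually periodic resolution by finitely generated projective $\QQ Q$-modules. Then $Q$ is of type $FP$ over $\QQ$.
\end{thm}

\begin{proof}
The group $Q$ is finitely generated, and we may assume that it is nontrivial. Let $F_*$ be the given resolution, tensored with $\RR$. Write each $F_k$ as a direct summand of a finitely generated free module $F'_k$, and extend the differentials and the augmentation by zero. This gives an augmented complex $F'_*$ containing $F_*$. By periodicity we can arrange that only finitely many different matrices occur as differentials. Choose the generating set $S$ so that it contains the supports of all their entries.

Let $h(x_0, \dots, x_k) = (1, x_0, \dots, x_k)$ be the usual contraction of the augmented complex $P_*$. Define an equivariant augmentation preserving chain map $\Phi: F'_* \rightarrow P_*$ inductively by $\Phi(y) = h \Phi(\partial y)$ on basis vectors $y$. Since $\partial y$ is a linear combination of elements $s y'$, with $s \in S$ and basis vectors $y'$, it follows by induction that $\Phi(y)$ is a linear combination of paths starting at $1$.

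For $n$ and $\Psi$ as in Proposition \ref{collapse} the map $\Psi \Phi: F_* \rightarrow O_*$ therefore vanishes in degree $n$. It is a homotopy equivalence, being an augmentation preserving map between projective resolutions. Hence $H^n(Q; M) = 0$ for every $\RR Q$-module $M$. Every $\QQ Q$-module is a direct summand of its tensor product with $\RR$, and so $\cd_\QQ Q < n$.
\end{proof}

\section{Groups of type $FP$} \label{section:fp}

In this section we apply Theorem \ref{periodic} to quotients by central subgroups.

\begin{thm} \label{centralquotient}
Let $C$ be a group of type $FP$ over $\QQ$, and let $z \in C$ be a central element of infinite order. Then $N = C/\langle z \rangle$ is of type $FP$ over $\QQ$, and $\cd_\QQ N = \cd_\QQ C - 1$.
\end{thm}

\begin{proof}
Put $R = \QQ C$. The element $z - 1$ is central and not a zero divisor, and $\QQ N = R/(z - 1)$. Starting with $M_0 = \QQ$, choose exact sequences
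$$
0 \rightarrow M_{j + 1} \rightarrow (\QQ N)^{n_j} \rightarrow M_j \rightarrow 0
$$
with $n_j$ finite. This is possible because, by induction, each $M_j$ has a finite resolution by finitely generated projective $R$-modules. We have $\pd_R M_{j + 1} \leq \max(1, \pd_R M_j - 1)$. So for large $j$ the module $M = M_j$ has a resolution $0 \rightarrow L_1 \rightarrow L_0 \rightarrow M \rightarrow 0$ by finitely generated projective $R$-modules. The snake lemma for multiplication by $z - 1$ gives an exact sequence
$$
0 \rightarrow M \rightarrow L_1/(z - 1) \rightarrow L_0/(z - 1) \rightarrow M \rightarrow 0.
$$
Splicing copies of this sequence to the previous ones we obtain an eventually periodic resolution of $\QQ$ by finitely generated projective $\QQ N$-modules. By Theorem \ref{periodic} the group $N$ is of type $FP$ over $\QQ$.

If $n = \cd_\QQ N$, the Lyndon-Hochschild-Serre spectral sequence gives $\cd_\QQ C \leq n + 1$, and $H^{n + 1}(C; V) \cong H^n(N; V)$ for every $\QQ N$-module $V$. This proves the formula.
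\end{proof}

For a transformation groupoid $G \ltimes X$ the loops of infinite order form an open and closed set. We denote the corresponding summand by the subscript $\infty$.

\begin{thm} \label{burghelea}
Let $G$ be a group with $\cd_\QQ G < \infty$ in which the centraliser of every element of infinite order is of type $FP_\infty$ over $\QQ$. Then
$$
HP_*(\D(G \ltimes X))_\infty = 0
$$
for every totally disconnected locally compact $G$-space $X$. In particular, $G$ satisfies Burghelea's conjecture.
\end{thm}

\begin{proof}
Let $g \in G$ have infinite order, with centraliser $C_g$ and fixed point set $X^g$. By Shapiro's lemma, the summand at the conjugacy class of $g$ has the same Hochschild homology, and hence the same cyclic homology, as the summand at $g$ for the groupoid $C_g \ltimes X^g$. So Lemma \ref{hyperbolic} gives
$$
HC_q(\D(G \ltimes X))_\infty \cong \bigoplus_{[g]} H_q(C_g/\langle g \rangle; \ccinfty(X^g)),
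$$
where the sum runs over the conjugacy classes of infinite order. Each $C_g$ is of type $FP$ over $\QQ$. By Theorem \ref{centralquotient} all summands vanish as soon as $q \geq \cd_\QQ G$. A cyclic module whose cyclic homology is bounded has trivial periodic cyclic homology.
\end{proof}

If $G$ is in addition torsion-free and satisfies the Baum-Connes conjecture with coefficients in $C_0(X)$, then Theorem \ref{burghelea} together with \eqref{units} and \cite{PY} yields
$$
K_*(C_0(X) \rtimes_r G) \otimes \CC \cong HP_*(\ccinfty(X) \rtimes G).
$$
The hypothesis on centralisers holds for instance in all semihyperbolic groups \cite{AB}.

\begin{thm} \label{centre}
The centre of a group of type $FP$ is finitely generated. In particular, this holds for the fundamental group of every closed aspherical manifold.
\end{thm}

\begin{proof}
Let $G$ be of type $FP$. Its centre $Z$ is torsion-free of finite rank $r$. Choose a subgroup $A \cong \ZZ^r$ of $Z$. Applying Theorem \ref{centralquotient} $r$ times we get $\cd_\QQ G/A < \infty$. Moreover $G/A$ is of type $FP_\infty$, since $G$ and $A$ are. By a theorem of Kropholler \cite{KROPHOLLER}, a group of type $FP_\infty$ with finite rational cohomological dimension has a bound on the orders of its finite subgroups. The abelian torsion group $Z/A$ is therefore finite.
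\end{proof}

\section{A counterexample in dimension two} \label{section:counterexample}

The aim of this section is to prove the following result.

\begin{thm} \label{counterexample}
There is an amenable ample groupoid $\G$ with compact unit space, which is a central extension of a principal ample groupoid $\N$ by $\ZZ = \langle z \rangle$, such that
\begin{enumerate}
\item $\G$ has homological dimension at most two over $\ZZ$,
\item $H_{2k}(\N; \CC) \neq 0$ for all $k \geq 1$,
\item $HP_0(\DG)_z \neq 0$.
\end{enumerate}
\end{thm}

Being amenable, $\G$ satisfies the Baum-Connes conjecture \cite{TU}. By \cite{PY} its complexified $K$-theory is thus the summand of $HP_*(\DG)$ at the units, and this is a proper summand.

We obtain $\N$ as a limit of longer and longer towers of finite complexes. Each complex carries a $2$-cocycle with nonzero top power, and each map in a tower has the effect of compressing the associated circle bundle into dimension two. The towers are built downwards from their top level, and it is essential that the local complexity at a given level does not depend on the height of the tower.

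\subsection{Fillings}

Let $K$ be a simplicial complex with an alternating integral $2$-cocycle $e$. For a simplex $\sigma$ let $\G_\sigma$ be the groupoid whose objects are the vertices of $\sigma$, and whose arrows are the triples $(u, k, v)$ with $k \in \ZZ$, multiplied by
\begin{equation} \label{extension}
(u, k, v)(v, l, w) = (u, k + l + e(u, v, w), w).
\end{equation}
Its nerve $M_\sigma$ is homotopy equivalent to a circle, and the loops $z_u = (u, 1, u)$ all represent the same generator of $H_1(M_\sigma)$. We regard the integral chain complexes $C_*(M_\sigma)$ as subcomplexes of the chain complex of $\bigcup_\sigma M_\sigma$.

\begin{dfn}
A filling of a simplicial map $f: K' \rightarrow K$ assigns to each pair $(u, v)$ of vertices of a simplex of $K'$ a chain $b_{uv}$, lying in $C_2(M_\sigma)$ for some simplex $\sigma$ containing $f(u)$ and $f(v)$, such that
$$
\partial b_{uv} = z_{f(v)} - z_{f(u)}, \qquad b_{uv} + b_{vw} = b_{uw}
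$$
whenever $u, v, w$ are vertices of a simplex of $K'$. The pair $(f, b)$ is $A$-bounded if each vertex of $K$ is the image of at most $A$ vertices, and each $b_{uv}$ has $\ell^1$-norm at most $A$ and involves only arrows $(x, k, y)$ with $|k| \leq A$.
\end{dfn}

Fillings can be pulled back along simplicial maps $K'' \rightarrow K'$.

\begin{dfn}
Let $m \geq 2$ be even. An $(m, A)$-cycle is a triple $(K, e, c)$ of the following kind. The finite simplicial complex $K$ has dimension $m$, and each vertex has at most $A$ neighbours. The alternating integral $2$-cocycle $e$ has values bounded by $4$. The integral $m$-cycle $c$ has coefficients bounded by $A$, and $\langle e^{m/2}, c \rangle \neq 0$.
\end{dfn}

For every even $m \geq 2$ there is an $(m, A)$-cycle for some $A$. Indeed, triangulate $\CC P^{m/2}$ so finely that the normalised Fubini-Study form has integral at most $1$ in absolute value over each triangle. The resulting real cocycle has the form $e_0 + \delta \beta$ with $e_0$ integral. Rounding the values of $\beta$ to integers gives a suitable cocycle $e$.

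\subsection{Lifting cycles}

The next result is the heart of the construction.

\begin{prop} \label{lifting}
For all $m$ and $A$ there is a constant $A'$ with the following property. For every $(3m, A)$-cycle $(K, e, c)$ there are a simplicial map $f: Z \rightarrow K$ with a filling $b$, and an $(m, A')$-cycle $(Z, f^* e, c')$, such that $(f, b)$ is $A'$-bounded.
\end{prop}

\begin{proof}
In order to get uniform bounds we treat all cycles at once. Let $(K, e, c)$ be the disjoint union of one $(3m, A)$-cycle from each isomorphism class. Colour the vertices with finitely many colours, so that distinct vertices at distance at most two get different colours. Then refine the colour of each vertex by recording the values of $e$ on the triangles containing it, listed by their colours. The colour sets of simplices form a finite complex $K_0$. The map $K \rightarrow K_0$ is injective on each simplex, and $e$ is the pullback of a cocycle on $K_0$, again denoted by $e$.

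Let $\P$ be the poset of simplices of $K_0$. By a $\P$-module we mean a covariant functor from $\P$ to rational vector spaces. For $\sigma \in \P$ let $\A(\sigma)$ be the space of rational functions with finitely many values on the set of simplices of $K$ over $\sigma$. Pushing forward to faces makes $\A$ a contravariant functor. The chain complexes of the closed simplices form a projective resolution of the constant $\P$-module $\QQ$. Hence $\Tor_*^\P(\A, \QQ)$ is the homology of the complex of chains on $K$ with finitely many different coefficients, and $c$ defines a class in $\Tor_{3m}^\P(\A, \QQ)$.

The class of $e$ is a morphism $\QQ \rightarrow \QQ[2]$ in the derived category of $\P$-modules. Through the objectwise tensor product it acts naturally on all complexes of $\P$-modules, and on $\Tor_*^\P(\A, \QQ)$ it induces the cap product. Let $V$ be the $\P$-module for which $V(\sigma)$ is the space of rational $2$-cycles of $M_\sigma$. We claim that $e$ acts as zero on $V$.

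To see this, choose a vertex $v_\sigma$ of each $\sigma \in \P$. Let $\tilde{\P}$ be the category with the same objects as $\P$, in which a morphism from $\sigma$ to $\tau \supseteq \sigma$ is an arrow from $v_\sigma$ to $v_\tau$ in $\G_\tau$. This is a central extension of $\P$ by $\ZZ = \langle z \rangle$, with class $\pm e$. So there is a Gysin triangle
$$
V[1] \longrightarrow \QQ\P \otimes^{L}_{\QQ \tilde{\P}} V \longrightarrow V \stackrel{\pm e}{\longrightarrow} V[2].
$$
Let $F(\sigma)$ be the space of rational $2$-cycles in the universal cover of $M_\sigma$, based at $v_\sigma$. Then $F$ is a $\tilde{\P}$-module on which $z - 1$ acts injectively. Neither $M_\sigma$ nor its universal cover has homology in degrees two and three, so in both cases the space of $2$-cycles is $C_3/\partial C_4$. It follows that
$$
\QQ \P \otimes^L_{\QQ \tilde{\P}} F \cong F/(z - 1) \cong V.
$$
The projection $F \rightarrow V$ therefore induces a section of the middle map in the triangle, which proves the claim. Consequently $e$ acts as zero on $V^{\otimes q}$ and on its direct summand $\Lambda^q V$, for every $q \geq 1$.

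For a simplex $\sigma$ of $K$ or $K_0$ let $\E_\sigma$ be the groupoid whose objects are the vertices of $\sigma$, and whose arrows from $u$ to $v$ are the chains $b \in C_2(M_\sigma)$ with $\partial b = z_v - z_u$, composed by addition. It is transitive, and its isotropy group is the free abelian group of $2$-cycles of $M_\sigma$. The rational chain complexes of the nerves of the $\E_\sigma$ form a complex $D$ of $\P$-modules with $H_q(D) = \Lambda^q V$. Each simplex of $\bigcup_\sigma N\E_\sigma$ belongs to $N\E_\sigma$ for a smallest $\sigma$, so the terms of $D$ are projective.

Write $T_j(X) = H_j(\A \otimes^L_\P X)$, and let $D_{\geq q}$ be the truncation of $D$ which retains the homology in degrees $\geq q$. There is an exact sequence
$$
T_j(D) \longrightarrow T_j(\QQ) \stackrel{\partial}{\longrightarrow} T_{j - 1}(D_{\geq 1})
$$
compatible with the action of $e$. Since $e$ acts as zero on $H_q(D)$ for $q \geq 1$, it maps $T_*(D_{\geq q})$ into the image of $T_*(D_{\geq q + 1})$. Hence $\partial(e^m \cap c) = e^m \partial(c)$ comes from $T_{m - 1}(D_{\geq m + 1}) = 0$. We conclude that $e^m \cap c$ lifts to an $m$-cycle in $\A \otimes_\P D$. After clearing denominators, a nonzero multiple of $e^m \cap c$ lifts to a cycle $c''$ with bounded integer coefficients.

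The cycle $c''$ is a chain on $\bigcup_{\sigma \subseteq K} N\E_\sigma$, and it involves only simplices lying over a finite set of simplices of $\bigcup_{\sigma \subseteq K_0} N\E_\sigma$. These simplices and their faces form a semisimplicial set of dimension $m$, in which each vertex belongs to a bounded number of simplices. Let $Z$ be its second barycentric subdivision, which is a simplicial complex, and let $c'$ be the subdivision of $c''$. The last vertex map assigns to the vertices and edges of $Z$ objects and arrows of the groupoids $\E_\sigma$, compatibly with composition on triangles. In other words, it gives a simplicial map $f: Z \rightarrow K$ with a filling $b$, and all these data are bounded by a single constant $A'$. Over each of the original cycles the class of $f_* c'$ is a nonzero multiple of $e^m \cap c$, so that $c'$ pairs nontrivially with $(f^* e)^{m/2}$ there.
\end{proof}

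\subsection{Restoring bounded geometry}

The constant $A'$ in Proposition \ref{lifting} depends on $A$. We now show that it can be reduced to a constant depending only on the dimension.

\begin{prop} \label{reset}
For every even $m \geq 2$ there is a constant $B_m$ such that for every $A$ there is a constant $A'$ with the following property. For every $(m, A)$-cycle $(Z, e, c)$ there are a simplicial map $g: K \rightarrow Z$ and an $(m, B_m)$-cycle $(K, g^* e, c')$, such that each vertex of $Z$ is the image of at most $A'$ vertices, and $g$ maps each ball of radius $m^2$ in the $1$-skeleton of $K$ into a simplex.
\end{prop}

\begin{proof}
Put $r = 2m + 1$. The constants $C, \epsilon$ and $h$ below depend only on $m$ and $A$. Colour the vertices of $Z$ with $A^2 + 1$ colours, so that distinct vertices at distance at most two get different colours. Place the colours at fixed points in general position in $\RR^r$, and extend linearly to a map $\phi: Z \rightarrow \RR^r$. Let $\rho$ be the $\ell^1$-distance between barycentric coordinates. There is a constant $C$ with
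\begin{equation} \label{bilipschitz}
\rho(x, x') \leq C \, |\phi(x) - \phi(x')|
\end{equation}
whenever $x$ and $x'$ lie in simplices with a common vertex, in particular whenever $\rho(x, x') \leq 1$. Put $\epsilon = 1/(20 C(m + 1))$.

Let $U$ be the set of pairs $(x, y) \in Z \times \RR^r$ with $|\phi(x) - y| < \epsilon$, where $(x, y)$ is identified with $(x', y)$ if $\rho(x, x') \leq 1$. In this case $\rho(x, x') \leq 2C\epsilon$, so the relation is transitive. The space $U$ is a manifold immersed in $\RR^r$, and each $x \in Z$ provides a chart $U_x$ onto the $\epsilon$-ball around $\phi(x)$. For $|v| < \epsilon/2$ we have mutually homotopic maps $j_v: Z \rightarrow U$ given by $j_v(x) = [x, \phi(x) + v]$.

Scale a fixed periodic triangulation of $\RR^r$ so that its simplices have diameter at most $h \leq \epsilon/(10 m^2)$. The simplices which lie in one of the charts form a finite complex $L \subseteq U$. It contains the images of all $j_v$, and the number of neighbours of a vertex is bounded in terms of $m$ alone. For each vertex $y$ of $L$ choose $x_y$ with $y \in U_{x_y}$, and let $g(y)$ be a vertex of $Z$ at which $x_y$ has maximal barycentric coordinate. The vertex $y$ is determined by its image in $\RR^r$ together with a simplex containing $x_y$. So the fibres of $g$ are bounded in terms of $m, A$ and $h$.

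If $y, y'$ are adjacent then $\rho(x_y, x_{y'}) \leq 4C\epsilon$. Using \eqref{bilipschitz} inductively along an edge path we get $\rho(x_y, x_{y'}) \leq 3C\epsilon < 1/(m + 1)$ whenever $y'$ lies in the ball of radius $m^2$ around $y$. Then $g(y')$ is a vertex of the smallest simplex containing $x_y$. Thus $g: L \rightarrow Z$ is simplicial and has the required effect on balls. For the same reason $g j_v(x)$ lies in the smallest simplex containing $x$, so $g j_v$ is homotopic to the identity.

It remains to find $c'$. For almost all $v$ the cycle $j_v(c)$ is transverse to the cells dual to the simplices of $L$. Its intersection numbers $c_v(\tau)$ with the cells dual to the $m$-simplices $\tau$ are the coefficients of an integral cycle $c_v$ homologous to $j_v(c)$ in $L$. The number of simplices of $Z$ which can contribute to $c_v(\tau)$ is bounded independently of $h$, and so is $|c_v(\tau)|$. Moreover $c_v(\tau) = 0$ unless $v$ lies within distance $2h$ of one of a bounded number of affine $m$-planes. For small $h$ the average $\bar{c}$ of the cycles $c_v$ therefore has coefficients bounded by $1$.

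Write $\bar{c} = c_v + \partial \beta$ for one of the cycles $c_v$ and a real chain $\beta$. Let $\beta'$ be obtained by rounding the coefficients of $\beta$ to integers. Then
$$
c' = c_v + \partial \beta' = \bar{c} + \partial(\beta' - \beta)
$$
is an integral cycle with coefficients bounded in terms of $m$ alone, and $g_* c'$ is homologous to $c$. We take $K$ to be the $m$-skeleton of $L$.
\end{proof}

\subsection{The limit groupoid}

Put $m_i = 2 \cdot 3^{i - 1}$. For each $n \geq 1$ choose an $(m_n, B_{m_n})$-cycle $K^n_n$, which exists by Proposition \ref{reset}. Applying Propositions \ref{lifting} and \ref{reset} alternately we obtain a tower
$$
K^1_n \stackrel{f}{\longrightarrow} K^2_n \stackrel{f}{\longrightarrow} \cdots \stackrel{f}{\longrightarrow} K^n_n
$$
with the following properties. Each $K^i_n$ is an $(m_i, B_{m_i})$-cycle, and its cocycle $e$ is pulled back from the top level. The map $f: K^i_n \rightarrow K^{i + 1}_n$ sends balls of radius $m_i^2$ into simplices. It has a filling $b$ such that $(f, b)$ is $A_i$-bounded, where $A_i$ does not depend on $n$. We write $c_n$ for the $2$-cycle on $K^1_n$.

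Let $X_n$ be the union of the $1$-skeleta of the $K^i_n$, with an additional edge from each vertex $x$ below the top level to $f(x)$. The size of a ball of radius $r$ around a vertex of level $i$ is bounded in terms of $r$ and $i$. For every $r$ choose a colouring of the vertices which separates distinct vertices at distance at most $r$, and which uses at each level a finite set of colours independent of $n$. The \emph{$r$-pattern} at a vertex is the isomorphism class of the pointed ball of radius $r$ around it, together with the levels, the simplices, the data $f, e, b, c_n$ insofar as they are supported in the ball, and the first $r$ colourings. At each level there are finitely many $r$-patterns.

Let $\Omega_i$ be the space of all limits of pointed decorated graphs $(X_n, x)$, where $x$ has level $i$ and $n \rightarrow \infty$. Here convergence means that each $r$-pattern is eventually constant. The space $\Omega_i$ is compact, metrisable and totally disconnected. Moving the base point defines a principal ample groupoid $\N$ with unit space $\Omega = \bigsqcup_i \Omega_i$. Thanks to the colourings, the orbit of $\omega \in \Omega$ identifies with the vertex set of the connected limit graph $X_\omega$. This graph carries an infinite tower of complexes $K^i_\omega$, some of whose lowest levels may be empty. By compactness, a compactly supported locally constant function on the space $\N^{(q)}$ of composable $q$-tuples determines a function on $(q + 1)$-tuples of vertices of $X_n$, of bounded level and diameter, uniquely up to a change for finitely many $n$.

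Pushing a finite connected subgraph of $X_\omega$ to a common level does not increase its diameter. Hence every finite set of vertices is mapped into a single simplex at all sufficiently high levels. We can therefore define $e(x_0, x_1, x_2)$ for any three vertices of $X_\omega$ by evaluating $e$ on their images at a high level, and the result does not depend on the level. This gives a locally constant alternating $2$-cocycle on $\N$. Let $\G$ be the central extension of $\N$ by $\ZZ$ defined by formula \eqref{extension}.

\begin{lemma} \label{amenable}
The groupoids $\N$ and $\G$ are amenable.
\end{lemma}

\begin{proof}
Let $x$ be a vertex of level at most $i$, with image $\bar{x}$ at level $i$. For vertices $v$ of level $i + 1$ put
$$
\lambda_x(v) = \max(0, m_i^2 - d(\bar{x}, f^{-1}(v))),
$$
where the distance is taken in the $1$-skeleton of $K^i_\omega$. The function $\lambda_x$ is supported on at most $3m_i + 1$ points and has $\ell^1$-norm at least $m_i^2$. Its values change by at most $1$ when $x$ moves along an edge. So the normalised functions change by at most $4(3m_i + 1)/m_i^2$ in $\ell^1$-norm. They depend only on a pattern of bounded radius at $x$, and we complete them by point masses at the levels above $i$. For $i \rightarrow \infty$ they form an approximately invariant continuous mean on $\N$. Amenability passes to extensions by $\ZZ$, see \cite{AR}.
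\end{proof}

\begin{lemma} \label{dimensiontwo}
The groupoid $\G$ has homological dimension at most two over $\ZZ$.
\end{lemma}

\begin{proof}
Let $L^i$ be the complex of $\ZZ\N$-modules whose stalk at $\omega$ is the oriented chain complex of $K^i_\omega$. We view it as a complex of $\ZZ\G$-modules. Finite subcomplexes are eventually mapped into simplices, so the augmentation $\varinjlim_i L^i \rightarrow \ZZ$ is a quasi-isomorphism.

Let $P$ be the part of the standard resolution of $\G$ over $\ZZ$ in degrees $0, 1, 2$, and put $\bar{P} = P/(z - 1)$. The stalk of $\bar{P}$ at $\omega$ consists of the chains of degree at most two on the nerve of the restriction of $\G$ to the orbit of $\omega$. By the defining identities of a filling, the assignments
$$
u \mapsto z_{f(u)}, \qquad (u, v) \mapsto b_{uv}
$$
on vertices and edges, extended by zero in higher degrees, define a chain map $L^i_* \rightarrow \bar{P}_{* + 1}$. It is a map of modules, because $f$ and $b$ are determined by patterns of bounded radius. We compose it with the connecting morphism of the exact sequence
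$$
0 \longrightarrow P \stackrel{z - 1}{\longrightarrow} P \longrightarrow \bar{P} \longrightarrow 0
$$
and obtain a morphism $L^i \rightarrow P$ in the derived category of $\ZZ\G$-modules.

The loop $z_{f(u)}$ lifts to a chain $(\gamma, z \gamma)$ with boundary $(z - 1)\gamma$. So, with the appropriate sign for the connecting morphism, the composition $L^i \rightarrow P \rightarrow \ZZ$ agrees with the augmentation on $H_0$. A morphism from a complex in nonnegative degrees to a module is determined by its effect on $H_0$. Hence the augmentation of $L^i$ factors through $P$, which is a complex of flat modules in degrees at most two.

For every right module $M$ and $q \geq 3$ the map $H_q(M \otimes^L_{\ZZ\G} L^i) \rightarrow H_q(\G; M)$ is thus zero. The direct limit of these maps is an isomorphism, and so $H_q(\G; M) = 0$.
\end{proof}

\begin{lemma} \label{nonzero}
The cycles $c_n$ define a nonzero class in $H_2(\N; \CC)$, supported on the restriction of $\N$ to $\Omega_1$.
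\end{lemma}

\begin{proof}
The homology of $\N$ is computed by the complex $\ccinfty(\N^{(*)})$. The antisymmetrisations of the cycles $c_n$ are determined by patterns of bounded radius, so they define a cycle $c \in \ccinfty(\N^{(2)})$ at level one. Consider the linear map
$$
\ccinfty(\N^{(2)}) \rightarrow \prod_n \CC \Big/ \bigoplus_n \CC, \qquad a \mapsto \Big( \sum_{x_0, x_1, x_2 \in X_n} a(x_0, x_1, x_2) \, e(x_0, x_1, x_2) \Big)_n.
$$
On tuples of bounded level and diameter in $X_n$, the function $e$ is defined and satisfies the cocycle identity once $n$ is large. So this map is well-defined and vanishes on boundaries. It sends $c$ to the sequence $(\langle e, c_n \rangle)_n$, all of whose terms are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counterexample}]
We replace $\G$ and $\N$ by their restrictions to the compact open set $\Omega_1$. These are equivalent to the restrictions to an open invariant subset of $\Omega$, so Lemma \ref{amenable} and Lemma \ref{dimensiontwo} remain valid. Lemma \ref{nonzero} shows that we still have $H_2(\N; \CC) \neq 0$.

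By Lemma \ref{hyperbolic} we have $HH_q(\DG)_z = 0$ for $q \geq 3$. Connes' exact sequence then shows that the periodicity operator $HC_{q + 2}(\DG)_z \rightarrow HC_q(\DG)_z$ is an isomorphism for all $q \geq 2$. Using Lemma \ref{hyperbolic} once more we obtain
$$
HP_0(\DG)_z \cong H_{2k}(\N; \CC) \cong H_2(\N; \CC) \neq 0
$$
for all $k \geq 1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
Juan M. Alonso and Martin R. Bridson.
\newblock Semihyperbolic groups.
\newblock {\em Proc. London Math. Soc. (3)}, 70:56--114, 1995.

\bibitem{AR}
Claire Anantharaman-Delaroche and Jean Renault.
\newblock {\em Amenable groupoids}.
\newblock Monographies de L'Enseignement Math\'ematique 36, Geneva, 2000.

\bibitem{ACM}
Guido Arnone, Guillermo Corti\~nas, and Devarshi Mukherjee.
\newblock Homology of {S}teinberg algebras.
\newblock {\em arXiv:2412.15112}, 2024.

\bibitem{BERNSHTEYN}
Anton Bernshteyn.
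\newblock Measurable versions of the {L}ov\'asz local lemma.
\newblock {\em Adv. Math.}, 353:153--223, 2019.

\bibitem{BURGHELEA}
Dan Burghelea.
\newblock The cyclic homology of the group rings.
\newblock {\em Comment. Math. Helv.}, 60:354--365, 1985.

\bibitem{CDMW}
Gregory R. Chambers, Dominic Dotterrer, Fedor Manin, and Shmuel Weinberger.
\newblock Quantitative null-cobordism.
\newblock {\em J. Amer. Math. Soc.}, 31:1165--1203, 2018.

\bibitem{CRAINIC}
Marius Crainic.
\newblock Cyclic cohomology of \'etale groupoids: the general case.
\newblock {\em $K$-Theory}, 17:319--362, 1999.

\bibitem{CM}
Marius Crainic and Ieke Moerdijk.
\newblock A homology theory for \'etale groupoids.
\newblock {\em J. Reine Angew. Math.}, 521:25--46, 2000.

\bibitem{DRANISHNIKOV}
Alexander N. Dranishnikov.
\newblock On a problem of {P}. {S}. {A}leksandrov.
\newblock {\em Mat. Sb.}, 135:551--557, 1988.

\bibitem{ECKMANN}
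Beno Eckmann.
\newblock Cyclic homology of groups and the {B}ass conjecture.
\newblock {\em Comment. Math. Helv.}, 61:193--202, 1986.

\bibitem{EISENBUD}
David Eisenbud.
\newblock Homological algebra on a complete intersection, with an application to group representations.
\newblock {\em Trans. Amer. Math. Soc.}, 260:35--64, 1980.

\bibitem{EM}
Alexander Engel and Micha{\l} Marcinkowski.
\newblock Burghelea conjecture and asymptotic dimension of groups.
\newblock {\em J. Topol. Anal.}, 12:321--356, 2020.

\bibitem{GOODWILLIE}
Thomas G. Goodwillie.
\newblock Cyclic homology, derivations, and the free loopspace.
\newblock {\em Topology}, 24:187--215, 1985.

\bibitem{GROMOV}
Michael Gromov.
\newblock Volume and bounded cohomology.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 56:5--99, 1982.

\bibitem{JI}
Ronghui Ji.
\newblock Nilpotency of {C}onnes' periodicity operator and the idempotent conjectures.
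\newblock {\em $K$-Theory}, 9:59--76, 1995.

\bibitem{KROPHOLLER}
Peter H. Kropholler.
\newblock On groups of type $(FP)_\infty$.
\newblock {\em J. Pure Appl. Algebra}, 90:55--67, 1993.

\bibitem{LR}
Kyung Bai Lee and Frank Raymond.
\newblock {\em Seifert fiberings}.
\newblock Mathematical Surveys and Monographs 166, American Mathematical Society, 2010.

\bibitem{MATUI}
Hiroki Matui.
\newblock \'{E}tale groupoids arising from products of shifts of finite type.
\newblock {\em Adv. Math.}, 303:502--548, 2016.

\bibitem{MPX}
Gary L. Miller, Richard Peng, and Shen Chen Xu.
\newblock Parallel graph decompositions using random shifts.
\newblock In {\em Proceedings of SPAA 2013}, pages 196--203. ACM, 2013.

\bibitem{MT}
Robin A. Moser and G\'abor Tardos.
\newblock A constructive proof of the general {L}ov\'asz local lemma.
\newblock {\em J. ACM}, 57(2):Art. 11, 2010.

\bibitem{OPENAI}
OpenAI.
\newblock The {B}ass trace conjecture and the characteristic-zero {K}aplansky idempotent conjecture.
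\newblock Preprint, github.com/openai/math, 2026.

\bibitem{PV}
Francesco Pagliuca and Christian Voigt.
\newblock Equivariant periodic cyclic homology for ample groupoids.
\newblock {\em arXiv:2506.06503}, 2025.

\bibitem{PY}
Valerio Proietti and Makoto Yamashita.
\newblock Chern character for torsion-free ample groupoids.
\newblock {\em arXiv:2509.07663}, 2025.

\bibitem{STEINBERG}
Benjamin Steinberg.
\newblock Modules over \'etale groupoid algebras as sheaves.
\newblock {\em J. Aust. Math. Soc.}, 97:418--429, 2014.

\bibitem{TU}
Jean-Louis Tu.
\newblock La conjecture de {B}aum-{C}onnes pour les feuilletages moyennables.
\newblock {\em $K$-Theory}, 17:215--264, 1999.

\end{thebibliography}

\end{document}
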